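\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\let\la=\langle
\let\ra=\rangle

\begin{document}

\title[Lie Powers and $v_1$-Periodic Exponents]{Lie Powers of Moore Modules and $v_1$-Periodic Exponents of Double Suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decompose the free spectral Lie algebra on a two-cell module over $K$-theory and bound the order of its Lie powers. The main result is that, at every prime, the $v_1$-periodic homotopy groups of a double suspension of finite order have an exponent depending only on that order. In particular, the mod $2$ Moore space $P^n(2)$ has a $v_1$-periodic exponent for $n\geq4$, and this exponent is at most $32$ for large $n$.
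\end{abstract}

\maketitle

\section{Introduction}

The study of decompositions of loop suspensions grew out of the exponent problem. Let $P^n(q)=S^{n-1}\cup_q e^n$. For odd $p$, Cohen, Moore and Neisendorfer~\cite{CMN} decomposed $\Omega P^n(p^r)$, and Neisendorfer~\cite{Ne} proved that the $p^{r+1}$-st power map on $\Omega^2P^n(p^r)$ is null. Theriault~\cite{Th} obtained exponents for $P^n(2^r)$ with $r\geq2$. Barratt conjectured that $p^{r+1}$ annihilates the homotopy groups of any double suspension whose identity has order $p^r$. The weak form of his conjecture asks only for some exponent. For finite complexes, the weak form is a special case of Moore's conjecture. To our knowledge it is undecided even for $P^n(2)$. The homotopy groups of these spaces contain elements of order $8$~\cite{CW}, and upper bounds are known in a range of degrees~\cite{Ba,MW}.

The obstacle is that the smash powers of $P^n(2)$, like those of most torsion complexes, are not wedges of Moore spaces. Selick and Wu~\cite{SW} therefore decomposed $\Omega\Sigma$ as a functor, using natural coalgebra decompositions of the tensor algebra $T(V)$. One looks for a large sub Hopf algebra of $T(V)$ that splits off as a coalgebra, and then studies the complement. Explicit split sub Hopf algebras were given by Li, Lei and Wu~\cite{LLW}. For $P^n(2)$, however, the indecomposable bottom factor of the loop space is the smallest natural complement $A^{\min}$~\cite{GSW}, whose homology is tied to hard problems in modular representation theory.

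In this article we carry out this program over $K$-theory, where the smash powers do split. There the sub Hopf algebra only has to respect one differential. It can be written down, and the part of the Lie algebra that it misses has at most four cells in each weight. This is enough to prove the $v_1$-periodic form of Barratt's weak conjecture.

Let $\Phi$ be the Bousfield--Kuhn functor of height one at a prime $p$. It takes pointed spaces to $K(1)$-local spectra and preserves finite limits. For every finite complex $W$ of type one, $[W,\Phi X]_*$ is the $v_1$-periodic homotopy of $X$ with coefficients in $W$. We say that an integer $m$ \textit{annihilates} a spectrum or module if $m$ times its identity map is null.

\begin{thm}\label{theorem1.1}
Let $p$ be any prime and let $r\geq1$. There are integers $N$ and $d$, depending only on $p^r$, such that the following hold for every suspension $X=\Sigma Y$ on which $p^r\cdot\id_X$ is null homotopic.
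\begin{enumerate}
\item[1)] If $Y$ is a connected co-$H$-space, in particular if $X$ is a double suspension, then $p^N$ annihilates $\Phi X$.
\item[2)] If $m\geq d$, then $p^{r+1}$ annihilates $KU\wedge\Phi(\Sigma^mX)$. Moreover $\Phi(\Sigma^mX)$ is annihilated by $p^{2r+2}$ for odd $p$, and by $2^{2r+3}$ for $p=2$.
\end{enumerate}
\end{thm}

Thus $p^N$ annihilates the $v_1$-periodic homotopy groups of $X$ with all coefficients at once. No finiteness is required of $X$. Assertion (2) shows that Barratt's bound $p^{r+1}$ itself holds in the $K$-theory of $\Phi$. For the mod $2$ Moore space we obtain the following.

\begin{thm}\label{theorem1.2}
The spectrum $\Phi P^n(2)$ has finite order for every $n\geq4$. It is annihilated by $32$ for all sufficiently large $n$.
\end{thm}

Heuts asked whether the Bousfield--Kuhn functor of a suspension of a type $h$ complex has a $v_i$-exponent for all $i<h$~\cite[Question (B1)]{He2}. Theorem~\ref{theorem1.1} answers this for double suspensions when $h=1$. The earlier upper bounds known to us come from the exponent theorems quoted above, and so concern Moore spaces other than $P^n(2)$ and spaces built from them. Thompson~\cite{Tho} computed $v_1$-periodic homotopy groups of odd primary Moore spaces, and periodic families of order $p^{r+1}$ were constructed in~\cite{ACL}.

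We do not prove the conjectures of Barratt and Moore themselves. Our results say nothing about $v_1$-torsion classes, and they do not cover arbitrary single suspensions. We also do not claim that the bounds $p^{2r+2}$, $2^{2r+3}$ and $32$ are sharp.

Both theorems follow from a statement about Lie powers. Let $L_n(A)$ be the $n$th homogeneous part of the free spectral Lie algebra on $A$, formed in $K(1)$-local $KU$-modules.

\begin{thm}\label{theorem1.3}
If $p^r$ annihilates the $KU$-module $A$, then $p^{r+1}$ annihilates $L_n(A)$ for every $n\geq1$.
\end{thm}

For odd $p$ we deduce this from Neisendorfer's theorem. For $p=2$ we give a direct proof, which includes the case $r=1$ where no exponent theorem is available. The elements $\tau_k$ used in it, and the idea of splitting off a sub Lie algebra that is free on acyclic generators, are those of Cohen, Moore and Neisendorfer~\cite{CMN,Co}. The splitting criterion is modelled on~\cite[Theorem 8.6]{SW} and~\cite[Theorem 5.2]{LLW}. Filtrations of Goodwillie layers of Moore spaces were used for a different purpose in~\cite{BH}. The main new step is to bound the complement by comparing it with the complement for the contractible Moore module $KU/1$.

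Section~\ref{section2} contains the facts on spectral Lie algebras and the splitting criterion. In section~\ref{section3} we introduce filtered Moore modules and the sub Hopf algebra. The decomposition theorem and the bound on the complement are in section~\ref{section4}. The three theorems above are proved in section~\ref{section5}. In section~\ref{section6} we apply the decomposition at higher chromatic heights.

\section{The Structure on Free Lie Algebras}\label{section2}

\subsection{Lie Algebras and Enveloping Algebras}

Let $\C$ be a stable presentably symmetric monoidal $\infty$-category with unit $\one$. A \textit{Lie algebra} in $\C$ is an algebra over the spectral Lie operad $\mathcal L$, normalized so that $\mathcal L(n)$ is a wedge of $(n-1)!$ copies of $S^0$. The free Lie algebra on $A$ is
$$
L(A)=\bigoplus_{n\geq1}L_n(A),\qquad L_n(A)=(\mathcal L(n)\otimes A^{\otimes n})_{h\Sigma_n}.
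$$
We write $\omega\colon A^{\otimes n}\to L_n(A)$ for the left-normed bracket. Symmetric monoidal functors preserving colimits commute with $L_n$. For a spectrum $Z$, the $n$th Goodwillie layer of the identity is $D_n(Z)=\Sigma L_n(\Sigma^{-1}Z)$.

Limits of Lie algebras are computed in $\C$. The derived indecomposables $Q\g$ define a colimit-preserving functor with $QL(A)=A$. Our Lie algebras will carry a grading by \textit{weight}, and we call them \textit{connected} if they are concentrated in positive weights. We use three known facts.
\begin{enumerate}
\item[(L1)] There is a natural tower under $\g$ with first stage $Q\g$ and $j$th fibre $L_j(Q\g)$~\cite{HH}. If $\g$ is connected, the tower is eventually constant in each weight, with value $\g$. Hence $Q$ detects equivalences of connected Lie algebras.
\item[(L2)] The functor giving an associative algebra its commutator Lie structure has a left adjoint $U$, and $UL(A)$ is the tensor algebra $T(A)$. Put $C(\g)=\one\oplus\Sigma Q\g$. Then $C$ takes products to tensor products, and there is a natural equivalence of algebras $U\g\simeq C(\Omega\g)$, where the product on the right comes from loop multiplication~\cite[Theorems A and B]{Kn}.
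\item[(L3)] The Hilton--Milnor theorem holds~\cite{AK,AB}:
$$
L_n(A_1\oplus\cdots\oplus A_m)\simeq\bigoplus_{w}L_{n/|w|}(w(A_1,\ldots,A_m)).
$$
Here $w$ runs over the basic products whose length $|w|$ divides $n$, and $w(A_1,\ldots,A_m)$ is the corresponding tensor product.
\end{enumerate}

\begin{lem}\label{lemma2.1}
Let $\g_i\to\g$ be an ordered family of maps of connected Lie algebras, with only finitely many $\g_i$ nonzero in each weight. If multiplication $\bigotimes_iU\g_i\to U\g$ is an equivalence, then the sum $\bigoplus_i\g_i\to\g$ is an equivalence in $\C$.
\end{lem}
\begin{proof}
Loop multiplication gives a map of Lie algebras $\prod_i\Omega\g_i\to\Omega\g$, whose underlying map is the desuspension of the sum. By (L2), $C$ takes it to the multiplication map. The assertion follows from (L1).
\end{proof}

\subsection{Split Sub Lie Algebras}

\begin{thm}\label{theorem2.2}
Let $f\colon\bb\to\g$ be a map of connected Lie algebras with $\g=L(A)$ free. If $Uf$ has a retraction as a map of graded objects of $\C$, then so does $f$.
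\end{thm}
\begin{proof}
Let $G=\Sigma\Omega$, formed in Lie algebras. By (L2), $QG\g$ is naturally equivalent to the augmentation ideal $\bar U\g$.

We first show that $G\g\to QG\g$ has a section in $\C$. It suffices to treat the universal case. There $\C$ is the category of symmetric sequences of spectra, graded by arity, and $A$ is the sphere in arity one. Then $QG\g=\bigoplus_{n\geq1}A^{\otimes n}$, and $A^{\otimes n}$ is the free $\Sigma_n$-spectrum on $S^0$. So it is enough that $G\g\to QG\g$ be onto on $\pi_0$ in each arity. By (L1), in each arity the fibre of this map is a finite extension of the objects $L_j(QG\g)$ with $j\geq2$. These are connective, and so the section exists.

Now write $\bar U\g\simeq\bar U\bb\oplus N$ and lift $N$ to $G\g$ by the section. This gives a map from the coproduct of Lie algebras
$$
G\bb\sqcup L(N)\longrightarrow G\g.
$$
It induces an equivalence on $Q$, so it is an equivalence. Collapsing $L(N)$ gives a retraction $\rho$ of $Gf$. Let $\Omega\g\to\Omega\bb$ be the adjoint of the composite of $\rho$ with the evaluation $G\bb\to\bb$. This is a retraction of $\Omega f$, and its suspension in $\C$ is the required map.
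\end{proof}

\subsection{Lie Powers over Morava $E$-theory}

Let $E$ be Morava $E$-theory of height $h$ at $p$, and let $\C_h$ be the category of $K(h)$-local $E$-modules. For $h=1$ we take $E=KU^\wedge_p$. The ring $E_*$ is even, torsion-free and graded local. Let $\kappa$ be its graded residue field. Since $\pi_1(E/p^s)=0$, the module $E/p^s$ is annihilated by $p^s$. Thus
\begin{equation}\label{equation2.1}
E/p^s\otimes E/p^t\simeq E/p^s\oplus\Sigma E/p^s\quad\textrm{for } s\leq t.
\end{equation}

\begin{lem}\label{lemma2.3}
Let $A$ be a finite sum of modules $\Sigma^eE/p^s$, with $s$ in a given set $S$. Then $L_n(A)$ is a finite sum of modules $L_j(\Sigma^eE/p^s)$ with $j\leq n$ and $s\in S$.
\end{lem}
\begin{proof}
Apply (L3). The words of length one give summands of the stated form. A longer word gives $L_j(A')$ with $j<n$, where $A'$ satisfies the hypothesis by~(\ref{equation2.1}). Now use induction on $n$.
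\end{proof}

The Burnside ring of $\Sigma_n$ acts on $L_n(A)$ through the stable cohomotopy of $B\Sigma_n$. For a positive integer $b$, the map $L_n(b\cdot\id_A)$ is multiplication by the class of the $\Sigma_n$-set $\{1,\ldots,b\}^n$. In particular
\begin{equation}\label{equation2.2}
L_2(b\cdot\id_A)=b+\tbinom b2\,t,
\end{equation}
where $t$ is the transfer $L_2(A)\to A\otimes A$ followed by the projection back to $L_2(A)$.

\begin{lem}\label{lemma2.4}
Let $p=2$ and let $z=\Sigma^eE$.
\begin{enumerate}
\item[1)] $L_j(z)=0$ unless $j$ is a power of $2$ and $j\leq2^{h+1}$. For even $e$, also $L_{2^{h+1}}(z)=0$.
\item[2)] Let $h=1$ and let $e$ be odd. Then $\pi_*L_2(z)$ is free of rank two over $E_*$ on even generators, and $\pi_*L_4(z)$ is free of rank one on an odd generator. The map $L_4(b\cdot\id_z)$ induces multiplication by $b^2$.
\end{enumerate}
\end{lem}
\begin{proof}
By periodicity we may take $e$ large. Assertion (1) is the theorem of Arone and Mahowald~\cite{AM} on the layers of $S^{e+1}$.

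For (2), the EHP sequence gives cofibre sequences~\cite{AM,Be}
$$
E\otimes D_j(S^e)\longrightarrow L_j(z)\longrightarrow L_{j/2}(z\otimes z)\qquad(j=2,4).
$$
The second map comes from the James--Hopf map, so it is natural for self-maps of $S^e$. For odd $m$ we have $D_2(S^m)=\Sigma^{m-1}\mathbb{RP}^\infty_m$, whose completed $K$-homology is free of rank one on an even generator. This gives the statement on $L_2(z)$. It also shows that $\pi_*L_2(z\otimes z)$ is free of rank one on an odd generator. By (1), $E\otimes D_4(S^e)=0$, so $L_4(z)\simeq L_2(z\otimes z)$. Under this equivalence $L_4(b\cdot\id)$ becomes $L_2(b^2\cdot\id)$. The operator $t$ on the odd group $\pi_*L_2(z\otimes z)$ factors through the even group $\pi_*z^{\otimes4}$, so it is zero. Now apply~(\ref{equation2.2}).
\end{proof}

\section{The Structure on Moore Modules}\label{section3}

In this section and the next, $p=2$ and $a=2^r$ with $r\geq0$. The value $a=1$ is allowed.

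\subsection{Filtered Moore Modules}

We work with decreasingly filtered objects $N=\{F^iN\}_{i\in\Z}$ of $\C_h$ under Day convolution. The underlying object $|N|=\operatorname{colim}F^iN$ and the associated graded object $\gr N$ are symmetric monoidal functors preserving colimits. Every filtration below is finite in each weight, so $\gr$ detects equivalences.

Let $\one\la i\ra$ be the filtered object with $F^j=E$ for $j\leq i$ and $F^j=0$ for $j>i$. Put $N\la i\ra=N\otimes\one\la i\ra$, and let $\epsilon\colon\one\la0\ra\to\one\la1\ra$ be the canonical map. Define $K_a$ by the cofibre sequence
$$
\one\la0\ra\xrightarrow{\ a\epsilon\ }\one\la1\ra\longrightarrow K_a.
$$
Then $|K_a|=E/a$. The module $\gr K_a$ is free on a \textit{top generator} $v$ of filtration $0$ and degree $1$, and a \textit{bottom generator} $u$ of filtration $1$ and degree $0$. For fixed $a$, a \textit{Moore object} is an object $\Sigma^eK_a\la i\ra$.

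For a finite sum $N$ of Moore objects, put $H(N)=\pi_*\gr N$ and $\bar H(N)=H(N)\otimes_{E_*}\kappa$. The boundary map $\pi_*\gr^iN\to\pi_{*-1}\gr^{i+1}N$ equals $a\partial$ for a unique differential $\partial$ on the free module $H(N)$. We normalize the generators so that $\partial v=u$. Both $H(N)$ and $\bar H(N)$ are acyclic for $\partial$, and maps of filtered objects commute with $\partial$.

\begin{lem}\label{lemma3.1}
Let $N$ and $N'$ be finite sums of Moore objects.
\begin{enumerate}
\item[1)] $N\otimes N'$ is a finite sum of Moore objects, and $\partial$ satisfies the Leibniz rule on $H(N\otimes N')=H(N)\otimes_{E_*}H(N')$.
\item[2)] For each homogeneous $x\in H(N)$ there is a map from a Moore object to $N$ sending $v$ to $x$ and $u$ to $\partial x$.
\item[3)] A map $N\to N'$ that is injective on $\bar H$ has a retraction.
\end{enumerate}
\end{lem}
\begin{proof}
(1). The map $a\epsilon\colon K_a\to K_a\la1\ra$ is null on $\one\la1\ra$. So it factors through a map $\Sigma\one\la0\ra\to K_a\la1\ra$, that is, an element of $\pi_1(E/a)=0$. Hence its cofibre $K_a\otimes K_a$ is $K_a\la1\ra\oplus\Sigma K_a$. The Leibniz rule holds for the boundary map, and therefore for $\partial$.

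(2). By linearity we may assume that $N=K_a$ and that $x$ is $v$ or $u$. For $v$ use the identity. For $u$ use the composite $\Sigma^{-1}K_a\la1\ra\to\one\la1\ra\to K_a$.

(3). The cokernel of $\bar H(N)\to\bar H(N')$ is acyclic. Choose homogeneous $x_i\in H(N')$ such that the $x_i$ and $\partial x_i$ give a basis of it. By (2) they determine a map $N''\to N'$ from a sum of Moore objects. The map $N\oplus N''\to N'$ is an isomorphism on $\bar H$. By Nakayama's lemma it is an isomorphism on $H$, so it is an equivalence.
\end{proof}

\subsection{A Sub Hopf Algebra of the Tensor Algebra}

In this subsection the ground field is $\F$. Let $V$ have basis $u,v$, let $T=T(V)$, and let $\mathfrak l\subset T$ be the free Lie algebra on $V$. Let $\partial$ be the derivation with $\partial v=u$ and $\partial u=0$. We grade $T$ by \textit{weight}, the word length, and by \textit{filtration}, the number of letters $u$.

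The part of $\mathfrak l$ of filtration one has basis $x_j=\mathrm{ad}(v)^{j-1}(u)$ for $j\geq1$. Put $\tau_k=x_{2^k}$ for $k\geq0$, so that $\tau_0=u$. Let $\bb\subset\mathfrak l$ be spanned by the elements of filtration at least two and by the $x_j$ with $j$ not a power of $2$. Then $\bb$ is stable under $\partial$, and it is an ideal in the sub Lie algebra of elements of positive filtration. It is zero in weights one and two. By the Poincar\'e--Birkhoff--Witt theorem, multiplication is an isomorphism
\begin{equation}\label{equation3.1}
U\bb\otimes\F[\tau_0]\otimes\F[\tau_1]\otimes\cdots\otimes\F[v]\cong T.
\end{equation}

\begin{prop}\label{proposition3.2}
There are bihomogeneous elements $w_\alpha\in\bb$ such that $U\bb$ is the free associative algebra on the elements $w_\alpha$ and $\partial w_\alpha$.
\end{prop}
\begin{proof}
Let $M=T/\bb T$. By~(\ref{equation3.1}) it has a basis of elements $fv^j$, with $f$ a monomial in the $\tau_k$. The $\tau_k$ commute with one another modulo $\bb$, and $\partial\tau_k\in\bb$. In $T$ we have
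$$
\partial(v^j)=\sum_{i=1}^j\tbinom ji\,x_iv^{j-i}.
$$
Therefore in $M$
$$
\partial(fv^j)=\sum_k\tbinom j{2^k}\,f\tau_k\,v^{j-2^k}.
$$
The coefficient $\binom j{2^k}$ is the $k$th binary digit of $j$. Thus $M$ is the tensor product over $k\geq0$ of the complexes $\F[\tau_k]\otimes\la1,v^{2^k}\ra$ with $\partial v^{2^k}=\tau_k$. Each has homology $\F$ in weight zero. So the positive weight part $\bar M$ of $M$ is acyclic.

The sequence $0\to T\otimes V\to T\to\F\to0$ is a free resolution over $U\bb$, by~(\ref{equation3.1}). Hence $\mathrm{Tor}_2^{U\bb}(\F,\F)=0$, and $U\bb$ is free on any homogeneous lift of a basis of $\bb/[\bb,\bb]$. Computing $\mathrm{Tor}_1$ from the same resolution gives an exact sequence of complexes
$$
0\longrightarrow\bb/[\bb,\bb]\longrightarrow M\otimes V\longrightarrow\bar M\longrightarrow0.
$$
The middle term is acyclic because $V$ is. So $\bb/[\bb,\bb]$ is acyclic, and it has a bihomogeneous basis of the form $\{w_\alpha,\partial w_\alpha\}$.
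\end{proof}

\section{Decompositions of Lie Powers}\label{section4}

\subsection{The Decomposition Theorem}

Fix an integer $e$ and place $K=\Sigma^eK_a$ in weight one. We use $u$, $v$ and $\tau_k$ also for free $E$-modules of rank one on these generators. Thus $v$ has weight $1$, filtration $0$ and degree $e+1$, and $\tau_k$ has weight $2^k$, filtration $1$ and degree $2^k(e+1)-1$.

\begin{thm}[Decomposition Theorem]\label{theorem4.1}
There is a sum $B$ of Moore objects of weights at least three, finite in each weight, and an equivalence of weight-graded filtered objects
$$
L(K)\simeq L(B)\oplus R(a)
$$
with the following properties.
\begin{enumerate}
\item[1)] $\gr R(a)\simeq L(v)\oplus\bigoplus_{k\geq0}L(\tau_k)$.
\item[2)] The boundary of the generator $\tau_k$ in $\pi_*\gr^2R(a)$ is $a\ell_k$, where $\ell_k$ does not depend on $a$.
\item[3)] $|R(1)|=0$, and there is a filtered map $\psi\colon R(1)\to R(a)$ such that $\gr\,\psi$ is the identity on $L(v)$ and is $L(a\cdot\id)$ on each $L(\tau_k)$.
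\end{enumerate}
\end{thm}
\begin{proof}
Let $w_\alpha$ be as in Proposition~\ref{proposition3.2}, of weight $m_\alpha$. Choose a sum of words $y_\alpha$, of the same weight and filtration, whose left-normed bracket is $w_\alpha$ modulo $2$. We make this choice once, for all $a$. By Lemma~\ref{lemma3.1} there is a Moore object $B_\alpha$ with a map $B_\alpha\to K^{\otimes m_\alpha}$ sending its generators to $y_\alpha$ and $\partial y_\alpha$. Place $B_\alpha$ in weight $m_\alpha$ and put $B=\bigoplus_\alpha B_\alpha$. Composing with $\omega$ gives a map of Lie algebras
$$
f_a\colon L(B)\longrightarrow L(K).
$$
In each weight, $Uf_a\colon T(B)\to T(K)$ is a map between finite sums of Moore objects. On $\bar H$ it is the inclusion $U\bb\otimes\kappa\to T\otimes\kappa$, by Proposition~\ref{proposition3.2}. So it has a retraction by Lemma~\ref{lemma3.1}(3). By Theorem~\ref{theorem2.2}, $f_a$ has a retraction. Let $R(a)$ be its cofibre.

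(1). We have $\gr L(K)=L(u\oplus v)$. Map $\tau_k$ to this Lie algebra by the class $\omega(uv^{2^k-1})$. Consider the multiplication
$$
T(\gr B)\otimes T(\tau_0)\otimes T(\tau_1)\otimes\cdots\otimes T(v)\longrightarrow T(u\oplus v).
$$
In each weight it is a map of finite free $E$-modules. After tensoring the homotopy groups with $\kappa$ it becomes~(\ref{equation3.1}), so it is an equivalence. Lemma~\ref{lemma2.1} now gives
\begin{equation}\label{equation4.1}
L(\gr B)\oplus L(v)\oplus\bigoplus_{k\geq0}L(\tau_k)\simeq L(u\oplus v).
\end{equation}
This proves (1). The maps in~(\ref{equation4.1}) are determined by the classes $\omega(y_\alpha)$, $\omega(\partial y_\alpha)$, $v$ and $\omega(uv^{2^k-1})$. Hence the decomposition~(\ref{equation4.1}) does not depend on $a$.

(2). The map $\omega\colon K^{\otimes2^k}\to L(K)$ is filtered. So the boundary of $\tau_k$ is $a\ell_k$, where $\ell_k$ is the image of $\omega(\partial(uv^{2^k-1}))$ in $\pi_*\gr R(a)$.

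(3). Since $|K_1|=0$, we have $|L(\Sigma^eK_1)|=0$, and so $|R(1)|=0$. The identity of $\one\la0\ra$ and multiplication by $a$ on $\one\la1\ra$ induce a map $\phi\colon\Sigma^eK_1\to\Sigma^eK_a$. On $\gr$ it sends $v$ to $v$ and $u$ to $au$. So $\gr L(\phi)$ multiplies the bracket of a word of filtration $i$ by $a^i$. Every summand in~(\ref{equation4.1}) is a free Lie algebra on sums of such brackets. Therefore $\gr L(\phi)$ preserves the decomposition~(\ref{equation4.1}), is the identity on $L(v)$, and is $L(a\cdot\id)$ on $L(\tau_k)$. Define $\psi$ to be the composite
$$
R(1)\longrightarrow L(\Sigma^eK_1)\xrightarrow{L(\phi)}L(\Sigma^eK_a)\longrightarrow R(a),
$$
where the first map is any section of the projection. Since $\gr L(\phi)$ preserves the summand $L(\gr B)$, the map $\gr\,\psi$ is as stated.
\end{proof}

\noindent\textbf{Note.} Let $R_n(a)$ be the weight $n$ part of $R(a)$. The summand $L_j(\tau_k)$ has filtration $j$. So Lemma~\ref{lemma2.4} shows that $\gr R_n(a)$ is concentrated in filtrations $0,\ldots,2^{h+1}$, whatever the value of $n$. This is the source of the uniform bounds.

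\begin{cor}\label{corollary4.2}
If an integer $m$ annihilates $|R_n(a)|$ for all $n$ and $e$, then it annihilates $L_n(\Sigma^eE/a)$ for all $n$ and $e$.
\end{cor}
\begin{proof}
The weight $n$ part of $|L(B)|$ is a retract of $\bigoplus_{j\leq n/3}L_j(A)$, where $A$ is a finite sum of suspensions of $E/a$. Apply Lemma~\ref{lemma2.3} and induction on $n$.
\end{proof}

\subsection{The Order of the Complement}

Let $h=1$. The graded ring $E_*$ has global dimension one, so an $E$-module is determined by its homotopy groups. A bounded abelian $p$-group is a sum of cyclic groups. Hence, at any prime,
\begin{equation}\label{equation4.2}
p^r\pi_*A=0\quad\Longrightarrow\quad A\simeq\bigoplus_i\Sigma^{e_i}E/p^{s_i}\ \textrm{ with all } s_i\leq r.
\end{equation}
In particular, $p^r$ annihilates $A$ as soon as it annihilates $\pi_*A$.

\begin{thm}\label{theorem4.3}
Let $h=1$ and $a=2^r\geq2$. Then $2a$ annihilates $L_n(\Sigma^eE/a)$ for all $n$ and $e$.
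\end{thm}
\begin{proof}
By Corollary~\ref{corollary4.2} it suffices to show that $2a\,\pi_*|R_n(a)|=0$. By Lemma~\ref{lemma2.4}, $R_n(a)=0$ unless $n$ is a power of $2$. The case $n=1$ is clear.

Let $n=2$. Then $|R_2(a)|=L_2(A)$ with $A=\Sigma^eE/a$. Since $a\cdot\id_A=0$, formula~(\ref{equation2.2}) gives $a+\binom a2t=0$. Also $at=0$, because $t$ factors through $A\otimes A$. Doubling the first relation gives $2a=0$.

Now let $n=2^k\geq4$. The only graded pieces of $R_n(a)$ that can be nonzero are
$$
\gr^0=L_n(v),\qquad\gr^1=\tau_k,\qquad\gr^2=L_2(\tau_{k-1}),\qquad\gr^4=L_4(\tau_{k-2}).
$$
The degree of $\tau_i$ is odd for $i\geq1$, and $\tau_0=u$ and $v$ have opposite parities. By Lemma~\ref{lemma2.4}, exactly one of $\gr^0$ and $\gr^4$ is nonzero. That piece and $\gr^1$ are free of rank one on odd generators, while $\gr^2$ is free of rank two on even generators.

Using periodicity, we grade homotopy groups modulo $2$ and regard them as $\Z_2$-modules. Put $\Lambda=\pi_0\gr^2\cong\Z_2^2$ and $\ell=\ell_k\in\Lambda$. By Theorem~\ref{theorem4.1}(3) and~(\ref{equation2.2}), $\psi$ acts on $\Lambda$ by
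$$
P=a+\tbinom a2t=\tfrac a2\bigl(2+(a-1)t\bigr).
$$

\textit{Case 1: $\gr^4\neq0$.} The boundary maps form a complex
$$
\Z_2\xrightarrow{\ a\ell\ }\Lambda\xrightarrow{\ g_a\ }\Z_2,
$$
whose homology is the associated graded of $\pi_*|R_n(a)|$. There is no further differential, by parity. For $a=1$ the complex is exact. Hence $\ell$ generates a direct summand of $\Lambda$ and $g_1$ is onto. By Lemma~\ref{lemma2.4}(2), $\psi$ acts on $\pi_*\gr^4$ by $a^2$, so $g_aP=a^2g_1$. Dividing by $a/2$ gives
$$
g_a\circ\bigl(2+(a-1)t\bigr)=2a\,g_1.
$$
Thus the cokernel of $g_a$, which is the odd homotopy group, is annihilated by $2a$. The kernel of $g_a$ has rank one and contains $a\ell$, so it equals $\Z_2\ell$. The even homotopy group is therefore $\Z/a$.

\textit{Case 2: $\gr^0\neq0$.} The homotopy of $F^0R_n(a)/F^2R_n(a)$ is a free $\Z_2$-module $W_a$ of rank two in odd degree, and $\tau_k$ generates a direct summand of it. The homotopy of $|R_n(a)|$ consists of the kernel and cokernel of the boundary map $\delta_a\colon W_a\to\Lambda$. For $a=1$ this map is an isomorphism, so $\ell=\delta_1\tau_k$ generates a direct summand of $\Lambda$.

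The relation $\delta_a\psi=P\delta_1$ shows that the image of $\delta_a$ contains $P\Lambda$. The image also contains $\delta_a\tau_k=a\ell$. Evaluating the same relation on $\tau_k$ gives $a^2\ell=P\ell$, that is, $t\ell=2\ell$. Now $t$ factors through the rank one module $\pi_0(\tau_{k-1}\otimes\tau_{k-1})$. Hence $t\Lambda\subset\Z_2\ell$. For every $y\in\Lambda$ it follows that
$$
2ay=2Py-(a-1)\,a\,ty\in\mathrm{Im}(\delta_a).
$$
So the cokernel of $\delta_a$ is annihilated by $2a$. Comparing ranks shows that $\delta_a$ is injective, which finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{theorem1.1}}\label{section5}

In this section $p$ is any prime, $h=1$ and $q=p^r$. For a spectrum or pointed space $Z$, put $\K Z=L_{K(1)}(KU\wedge Z)$. Then $\K D_n(Z)\simeq\Sigma L_n(\Sigma^{-1}\K Z)$.

The passage from spaces to Lie powers is due to Bousfield and Heuts. We need it in the following form.

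\begin{lem}\label{lemma5.1}
There is an integer $d(q)$ such that, for all $m\geq d(q)$ and all pointed spaces $Y$,
$$
\Phi(P^m(q)\wedge Y)\simeq L_{K(1)}\bigoplus_{n\geq1}D_n(\Sigma^\infty P^m(q)\wedge Y).
$$
\end{lem}
\begin{proof}
We recall the setting of~\cite{Bo} and~\cite[Sections 2 and 3]{He1}. The category $\mathcal S_{v_1}$ is a localization of the category of rationally trivial pointed spaces of some fixed connectivity. The localization functor $L_1^f$ preserves colimits and does not change $\Phi$. On $\mathcal S_{v_1}$ the functor $\Phi$ has a left adjoint $\Theta$, and $\Phi\Theta Z\simeq L_{K(1)}\bigoplus_nD_n(Z)$.

Let $W$ be the double suspension of a sufficiently connected finite type one complex with a $v_1$ self-map. Then $L_1^fW\simeq\Theta L_{K(1)}\Sigma^\infty W$; see~\cite[Section 5]{Bo} and the proof of~\cite[Theorem 2.13]{He1}. This applies to $W=P^m(q)$ for large $m$. Smashing with $Y$ is a colimit construction, so $L_1^f(W\wedge Y)\simeq\Theta L_{K(1)}\Sigma^\infty(W\wedge Y)$. Apply $\Phi$.
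\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.3}]
First let $A=\Sigma^eE/p^s$ with $s\leq r$. For $p=2$ apply Theorem~\ref{theorem4.3}. For odd $p$, the $p^{s+1}$-st power map on $\Omega^2P^m(p^s)$ is null for $m\geq3$~\cite{Ne}. Hence $p^{s+1}$ annihilates $\Phi P^m(p^s)$. Take $m$ large with $m\equiv e\pmod 2$. By Lemma~\ref{lemma5.1}, $\Sigma L_n(A)$ is a retract of $\K\Phi P^m(p^s)$, so $p^{s+1}$ annihilates it.

By Lemma~\ref{lemma2.3}, the theorem holds for finite sums of such modules. By~(\ref{equation4.2}), a general $A$ is a filtered colimit of finite sums $A_i$. The colimit of the $L_n(A_i)$ in ordinary $E$-modules has homotopy groups annihilated by $p^{r+1}$. It is therefore already $K(1)$-local, and so it is $L_n(A)$. Now apply~(\ref{equation4.2}) again.
\end{proof}

\begin{prop}\label{proposition5.2}
Let $m\geq d(q)$, let $Y$ be any pointed space and put $Z=\Phi(P^m(q)\wedge Y)$. Then $p^{r+1}$ annihilates $\K Z$. The spectrum $Z$ is annihilated by $p^{2r+2}$ for odd $p$, and by $2^{2r+3}$ for $p=2$.
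\end{prop}
\begin{proof}
The module $\K(P^m(q)\wedge Y)\simeq\Sigma^{m-1}E/q\otimes\K Y$ is annihilated by $q$. So the first assertion follows from Lemma~\ref{lemma5.1} and Theorem~\ref{theorem1.3}.

For odd $p$, the $K(1)$-local spectrum $Z$ is the fibre of $\psi^g-1\colon\K Z\to\K Z$, where $g$ generates $\Z_p^\times$ topologically. Hence $p^{2r+2}$ annihilates $Z$.

For $p=2$, $Z$ is the fibre of $\psi^3-1$ on $L_{K(1)}(KO\wedge Z)$. Since $KO\wedge C\eta\simeq KU$, the spectrum $Z\wedge C\eta$ is the fibre of a self-map of $\K Z$. So it is annihilated by $2^{2r+2}$. As $2\eta=0$, the degree two map of the sphere factors through $C\eta$. Hence $2^{2r+3}$ annihilates $Z$.
\end{proof}

To remove the connectivity hypothesis we use Barratt's argument~\cite{Ba}.

\begin{lem}\label{lemma5.3}
Let $X=\Sigma Y$ with $Y$ connected and $q\cdot\id_X$ null. For each $j\geq0$ there is a pointed space $Y'$ such that $q^j\cdot\id_{\Phi X}$ factors through $\Phi(\Sigma Y^{\wedge2^j}\wedge Y')$.
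\end{lem}
\begin{proof}
Let $W$ be the wedge of $q$ copies of $X$, with inclusions $\iota_i$, pinch map $c\colon X\to W$ and fold map $\nabla\colon W\to X$. Let $F$ be the homotopy fibre of $W\to X^q$. The map $\Phi(c)-\sum_i\Phi(\iota_i)$ becomes null in $\Phi(X^q)$, so it lifts to $\Phi F$. Since $\nabla c$ is null, composing with $\Phi(\nabla)$ shows that $q\cdot\id_{\Phi X}$ factors through $\Phi F$.

By Porter's theorem~\cite{Po}, $F$ is a wedge of spaces $\Sigma(\Omega X)^{\wedge l}$ with $l\geq2$. By the James splitting it is a wedge of spaces $\Sigma Y^{\wedge n}$ with $n\geq2$. Thus $F\simeq\Sigma Y^{\wedge2}\wedge Y'$ for some $Y'$. The degree $q$ map on $F$ is again null, because $\Sigma Y$ is a smash factor of $F$. The assertion follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.1}]
The cofibre of the null map $q\cdot\id_X$ is $P^2(q)\wedge Y$. So $X$ is a retract of $P^2(q)\wedge Y$, and $\Sigma^mX$ is a retract of $P^{m+2}(q)\wedge Y$. Assertion (2) follows from Proposition~\ref{proposition5.2}; here $KU\wedge\Phi(\Sigma^mX)$ is already $K(1)$-local, as it has finite order.

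For (1), choose $j$ such that $m=2^j\geq d(q)$. By Lemma~\ref{lemma5.3}, $q^j\cdot\id_{\Phi X}$ factors through $\Phi(\Sigma Y^{\wedge m}\wedge Y')$. The space $\Sigma Y^{\wedge m}\wedge Y'$ is a retract of $P^2(q)\wedge Y^{\wedge m}\wedge Y'$. Since $Y$ is a co-$H$-space, it is a retract of $\Sigma\Omega Y$. Hence $\Sigma Y^{\wedge m}\wedge Y'$ is a retract of
$$
P^{m+2}(q)\wedge(\Omega Y)^{\wedge m}\wedge Y'.
$$
By Proposition~\ref{proposition5.2} we may take $N=rj+2r+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.2}]
For $n\geq4$ the space $P^n(2)$ is a double suspension whose identity has order $4$, so Theorem~\ref{theorem1.1}(1) applies. For $n\geq d(2)$, apply Proposition~\ref{proposition5.2} with $q=2$ and $Y=S^0$. This gives the bound $2^5$.
\end{proof}

\section{Lie Powers at Higher Heights}\label{section6}

Theorem~\ref{theorem4.1} holds at every height. As an application, the Goodwillie layers of the mod $2$ Moore space have uniformly bounded order after each $K(h)$-localization.

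\begin{thm}\label{theorem6.1}
Let $p=2$ and $h\geq1$. There is an integer $c$, depending only on $h$, such that $2^{cr}$ annihilates $L_{K(h)}D_n(\Sigma^eS/2^r)$ for all $n\geq1$, $r\geq1$ and $e\in\Z$.
\end{thm}
\begin{proof}
Put $a=2^r$. Since $|R_n(1)|=0$, the module $|R_n(a)|$ is the underlying module of the cofibre of $\psi$. The graded pieces of this cofibre vanish in filtration $0$ and in filtrations above $2^{h+1}$. In filtration $i\geq1$, the piece is either zero or the cofibre of $L_i(a\cdot\id)$ on some $L_i(\tau_k)$.

Let $x$ be the class of $\{1,\ldots,a\}^i$ in the Burnside ring of $\Sigma_i$. The number of points fixed by any subgroup is one of $a,a^2,\ldots,a^i$. Hence $\prod_{j=1}^i(x-a^j)=0$, and so $x$ divides $a^{i(i+1)/2}$. The cofibre of multiplication by $x$ is therefore annihilated by $a^{i(i+1)}$. It follows that $a^{c'}$ annihilates $|R_n(a)|$, where
$$
c'=\sum_{i=1}^{2^{h+1}}i(i+1).
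$$
By Corollary~\ref{corollary4.2}, $a^{c'}$ annihilates $L_{K(h)}(E\wedge Z)$ for $Z=D_n(\Sigma^eS/a)$.

By the theorem of Hopkins and Ravenel, the $K(h)$-local sphere lies in the thick tensor ideal generated by $E$; see~\cite{Ma}. So there is an integer $s$, depending only on $h$, such that $L_{K(h)}Z$ is a retract of an $s$-fold extension of spectra of the form $L_{K(h)}(E\wedge Z\wedge Z')$. Take $c=sc'$.
\end{proof}

\noindent\textbf{Note.} For $h\geq2$, Lemma~\ref{lemma5.1} is not available for Moore spaces. Theorem~\ref{theorem6.1} therefore bounds the layers only, and does not give an exponent for the $v_h$-periodic homotopy groups of $P^n(2)$.

\end{document}
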